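\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newcommand{\M}{{\cal M}}
\newcommand{\Mb}{\overline{\cal M}}
\newcommand{\Mc}{{\cal M}^{\rm ct}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cP}{{\cal P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bn}{{\bf n}}
\newcommand{\gwiig}[1]{\left< \hspace{-2pt} \left< \, #1 \,
    \right> \hspace{-2pt} \right>_{g}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}

\title{Vanishing Identities and the Odd Cohomology \\ of Moduli Spaces of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $\M_{g,n} \subset \Mc_{g,n} \subset \Mb_{g,n}$ be the moduli stacks of smooth curves, curves of compact type and stable curves over $\mathbb{C}$. Cohomology and Chow groups are taken with rational coefficients. Every tautological relation on $\Mb_{g,n}$ gives a differential equation for the Gromov-Witten potentials $F_{0}, \ldots, F_{g}$ of all compact symplectic manifolds. Such an equation usually expresses a quantity of genus $g$ through lower genera. The identity
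\[ \sum_{j=0}^{m} (-1)^{j} \gwiig{\tau_{j}(\gamma_{\alpha}) \, \tau_{m-j}(\gamma^{\alpha})} = 0,
   \qquad m > 2g, \]
conjectured by K. Liu and Xu \cite{LkX}, is of another kind. X. Liu \cite{L} proved it for $m \geq 3g + \delta_{g,0}$ and showed that it is equivalent to a statement in genus $g+1$. It was proved in general by X. Liu and Pandharipande \cite{LP}, from a relation on $\Mb_{g+1}$ all of whose terms lie on the boundary.

Let us call a tautological relation without interior term a {\it vanishing identity}. If its terms remain non-zero on the open parts of the boundary divisors, then they are the residues of a cohomology class of odd degree on the moduli space of smooth curves. The sums of Liu and Xu have too high a degree for this (cf. \cite{I1}). We construct vanishing identities in codimension between $2g/3$ and $g$ which do have non-zero residues. They show that $\M_{g}$ has odd cohomology already in degree about $4g/3$.

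Give the markings of $\Mc_{g,n}$ weights $a_{i}$ with sum zero, write $a_{I} = \sum_{i \in I} a_{i}$, and put
\[ \theta := \frac{1}{2} \sum_{i} a_{i}^{2} \psi_{i} - \frac{1}{2} \sum_{D} a_{D}^{2} \, [D],
   \qquad \Theta_{g} := \frac{\theta^{g}}{g!}. \]
Here $D$ runs over the boundary divisors, and $a_{D}$ is the total weight on one side of the node. For $h \geq 1$ and a finite set $I$, consider curves of genus $h$ marked by $I \cup \{x, \star\}$, where $x$ has weight $0$ and $\star$ has weight $-a_{I}$. Let $\pi$ forget all markings except $\star$, and define
\[ P_{h,m}(I) := \pi_{*} \left( \psi_{x}^{m} \, \Theta_{h} \right). \]
This is a homogeneous polynomial of degree $2h$ in the variables $a_{i}$, $i \in I$. Its coefficients are tautological classes of codimension $h+m-1-|I|$ on $\Mc_{h,1}$. Let $\xi_{h}: \Mc_{h,1} \times \Mc_{g-h,1} \rightarrow \Mc_{g}$ be the gluing map and let $\partial_{i} = \partial / \partial a_{i}$. The new identities are as follows.

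\begin{thm} \label{thm:rel}
Let $g \geq 2$ and $k \geq 1$. Divide $N = \{1, \ldots, 3k\}$ into triples $N_{1}, \ldots, N_{k}$ and put
\[ {\sf D}_{\alpha} := \prod_{i<j, \,\, i,j \in N_{\alpha}} (\partial_{i} - \partial_{j})^{2}. \]
Let ${\sf F}$ be a homogeneous polynomial of degree $2g+1$ in the differences $\partial_{i} - \partial_{j}$ which is divisible by ${\sf D}_{1} \cdots {\sf D}_{k}$. Then
\begin{equation} \label{eqn:main}
 \sum_{h=1}^{g-1} \xi_{h*} \,\, {\sf F} \Big( \sum_{I \sqcup J = N}
      a_{I} \,\, P_{h,k}(I) \times P_{g-h,k+1}(J) \Big) = 0
\end{equation}
in the Chow group $CH^{g-k}(\Mc_{g})$.
\end{thm}

Let $\cP(e)$ be the set of partitions of $e$ in which every part exceeds the number of parts. In particular, $\cP(0)$ consists of the empty partition. Our main result comes from the residues of \eqref{eqn:main}.

\begin{thm} \label{thm:odd}
(a) If $g \geq 10$, then $H^{i}(\M_{g}) \neq 0$ for every odd $i$ with
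\[ \frac{4g-1}{3} \leq i \leq 2g-3. \]

(b) If $3 \leq k \leq (g-1)/3$ and $E = \min \{ \frac{k}{2}, \, \frac{g-1}{3} - k \}$, then
\[ \dim H^{2g-2k-1}(\M_{g}) \geq \sum_{0 \leq e \leq E} |\cP(e)|. \]

(c) If $g \geq 4$, then $\dim H^{2g-3}(\M_{g}) \geq \lfloor (g-1)/3 \rfloor$.

\noindent
Each of these statements about a group $H^{i}(\M_{g})$ holds already for its graded piece of weight $i+1$.
\end{thm}

By the second Rogers-Ramanujan identity, $|\cP(e)|$ counts the partitions of $e$ into parts congruent to $\pm 2$ modulo $5$, so that $\log |\cP(e)| \sim 2\pi \sqrt{e/15}$. Hence for each $c$ with $4/3 < c < 2$ there is a constant $C>0$ such that
\[ \dim H^{i}(\M_{g}) \geq e^{C \sqrt{g}} \]
when $i$ is odd, $i/g \rightarrow c$ and $g$ is large.

We compare this with earlier work. In degrees up to about $2g/3$, the cohomology of $\M_{g}$ is the polynomial ring on the $\kappa$ classes (\cite{Har}, \cite{Bo}, \cite{RW}, \cite{MW}), so it has no odd part. The Euler characteristic \cite{HZ} forces many non-tautological classes to exist, but does not locate them. The infinite families obtained from graph complexes by Chan, Galatius and Payne \cite{CGP} and by Payne and Willwacher (\cite{PW1}, \cite{PW2}) lie in degrees at least $3g - O(1)$. The non-tautological bielliptic classes of \cite{vZ} and \cite{ACC} have degree $2g-2$. As far as we know, Theorem~\ref{thm:odd} gives the first non-tautological classes below degree $2g-2$ for large $g$. It shows that the first degree with odd cohomology is at most $4g/3 + O(1)$, which is twice the stable range. We do not prove that the constant $4/3$ is optimal. For $g=4$, part (c) recovers the class in $H^{5}(\M_{4})$ discovered by Tommasi \cite{T}.

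The proof joins two known ideas. The first is a relation among double ramification cycles from \cite{BSSZ}, which Buryak \cite{Bu} used to construct commuting Hamiltonians. We apply it with the powers $\psi^{k}$ and $\psi^{k+1}$, where $k$ may be as large as $g/3$. Each interior term then involves a collision of at least $k+1$ markings. The second is that a product of $k$ discriminants vanishes whenever $k+1$ variables coincide. This is familiar from the Read-Rezayi wave functions (\cite{RR}, \cite{CGT}), and it removes all interior terms. Most of our work consists in showing that the boundary terms survive.

In Section~\ref{sec:res} we prove Theorem~\ref{thm:rel} and pass from vanishing identities to cohomology classes. Section~\ref{sec:one} contains the calculations needed on each side of a node. They are combined in Section~\ref{sec:proof} to prove Theorem~\ref{thm:odd}.

\section{Vanishing identities and their residues}
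\label{sec:res}

For integral weights, $\theta$ is the pull-back of the normalized theta divisor of the universal Jacobian under the Abel-Jacobi section (\cite{Hai}, \cite{GZ}). This has three standard consequences. They are polynomial identities in the weights, so they also hold for indeterminate weights with sum zero.
\begin{itemize}
\item We have $\theta^{g+1} = 0$ in the Chow ring of $\Mc_{g,n}$ (cf. \cite{DM}).
\item The class $\theta$ is a pull-back under the map forgetting a marking of weight zero.
\item On a boundary divisor, $\theta$ restricts to the sum of the classes $\theta$ of the two sides. The branches of the node carry the weights which make the sum on each side zero.
\end{itemize}
In particular $\Theta_{g}$ restricts to $\Theta_{h} \times \Theta_{g-h}$, where $\Theta_{0}=1$.

The next lemma is a compact type form of the relations in \cite{BSSZ}.

\begin{lem} \label{lem:basic}
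Let $x$ be a marking of weight zero and let $y$ be any other marking. Then
\[ \Theta_{g} \cdot \Big( a_{y} \psi_{y} + \sum_{D} a_{D} \, [D] \Big) = 0, \]
where $D$ runs over the boundary divisors separating $x$ from $y$, and $a_{D}$ is the weight on the side of $x$.
\end{lem}
{\bf Proof}:
Change the weights of $x$ and $y$ to $t$ and $a_{y}-t$, and differentiate $\theta^{g+1}=0$ at $t=0$.
$\Box$

We call a polynomial in the weights {\it $k$-degenerate} if it is a sum of terms, each of which depends on some $k+1$ of the variables only through their sum.

\begin{lem} \label{lem:pigeon}
Suppose that the variables are divided into $k$ groups. A constant coefficient operator which is divisible by $\partial_{i} - \partial_{j}$ for all $i \neq j$ in a common group annihilates every $k$-degenerate polynomial.
\end{lem}
{\bf Proof}:
Among any $k+1$ variables, two belong to the same group.
$\Box$

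All our operators are polynomials in the differences $\partial_{i} - \partial_{j}$. They therefore act on functions on the hyperplane where the weights sum to zero.

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:rel}}:

Take the markings $N \cup \{x,y\}$ with $a_{x}=a_{y}=0$. Multiply the relation of Lemma~\ref{lem:basic} by $\psi_{x}^{k} \psi_{y}^{k+1}$ and push it forward to $\Mc_{g}$. Consider the divisor which has genus $h$ and markings $I \cup \{x\}$ on one side, and markings $J \cup \{y\}$ on the other. For $0<h<g$ it contributes
\[ a_{I} \,\, \xi_{h*} \left( P_{h,k}(I) \times P_{g-h,k+1}(J) \right). \]
For $h=0$ its contribution has the factor $\int_{\Mb_{0,|I|+2}} \psi_{x}^{k}$, which vanishes unless $|I|=k+1$. This contribution depends on the weights in $I$ only through $a_{I}$, so it is $k$-degenerate. The same is true for $h=g$, where $|J|=k+2$. Now apply ${\sf F}$ and use Lemma~\ref{lem:pigeon}.
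$\Box$

\vspace{10pt}
Consider any identity $\sum_{h=1}^{g-1} \xi_{h*} \gamma_{h} = 0$ in $CH^{d}(\Mc_{g})$. For $h<g/2$ we define its {\it residue}
\[ r_{h} := \left. \left( \gamma_{h} + \gamma_{g-h}^{t} \right) \right|_{\M_{h,1} \times \M_{g-h,1}}
   \in H^{2d-2}(\M_{h,1} \times \M_{g-h,1}), \]
where the superscript $t$ interchanges the two factors.

\begin{lem} \label{lem:gysin}
If $b$ such identities have linearly independent residue vectors $(r_{h})_{h<g/2}$, then $\dim {\rm gr}^{W}_{2d} H^{2d-1}(\M_{g}) \geq b$.
\end{lem}
{\bf Proof}:
Let $U \subset \Mc_{g}$ be the locus of curves with at most one node. Then $U \setminus \M_{g}$ is a disjoint union of smooth divisors $B_{h}$ with $1 \leq h \leq g/2$, and $B_{h} = \M_{h,1} \times \M_{g-h,1}$ for $h<g/2$. The Gysin sequence
\[ H^{2d-1}(\M_{g}) \longrightarrow \bigoplus_{h} H^{2d-2}(B_{h})(-1) \longrightarrow H^{2d}(U) \]
is an exact sequence of mixed Hodge structures. Each identity gives an element in the kernel of the second map, with component $r_{h}$ for $h<g/2$. This element is algebraic, so it lies in the lowest weight $2d$ of the middle term. The lemma follows because ${\rm gr}^{W}_{2d}$ is exact.
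$\Box$

Let us also say what \eqref{eqn:main} means in Gromov-Witten theory. By interpolation, it is a finite linear combination of push-forwards of the relations $\psi_{x}^{k} \psi_{y}^{k+1} \theta^{g+1} = 0$ with integral weights. By \cite{CJ}, these extend to tautological relations on the moduli spaces of stable curves, in which every additional term has a non-separating node. Thus \eqref{eqn:main} extends to a vanishing identity on $\Mb_{g}$, and it gives a universal equation involving only $F_{0}, \ldots, F_{g-1}$. If some residue is non-zero, then the identity is not a sum of relations glued in from lower genus, since those have zero residues.

\section{Formulas on one side of a node}
\label{sec:one}

The class $\lambda_{h} \lambda_{h-1}$ vanishes on every boundary divisor of $\Mb_{h,n}$ except those with a rational tail (cf. \cite{F}). The kernel of $H^{*}(\Mb_{h,1}) \rightarrow H^{*}(\M_{h,1})$ is spanned by classes pushed forward from the boundary. Therefore
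\[ \varepsilon(\gamma) := \int_{\Mb_{h,1}} \lambda_{h} \lambda_{h-1} \, \gamma \]
depends only on the restriction of $\gamma$ to $\M_{h,1}$. For degree reasons, $\varepsilon(P_{h,m}(J))=0$ unless $|J|=m$. We will use the following formula on the side of larger genus.

\begin{lem} \label{lem:socle}
For each $h \geq 1$ there is a constant $C_{h}>0$ such that, whenever $|J|=m \geq 1$,
\[ \varepsilon(P_{h,m}(J)) = C_{h} \sum_{\emptyset \neq S \subset J}
      \frac{(|S|-1)! \, (m-|S|)!}{m!} \,\, a_{S}^{2h}. \]
\end{lem}
{\bf Proof}:
For weights $b_{0}, \ldots, b_{m}$ with sum zero, and one more marking $x$ of weight zero, put
\[ G_{m}(b_{0}, \ldots, b_{m}) := \int_{\Mb_{h,m+2}} \lambda_{h} \lambda_{h-1} \, \psi_{x}^{m} \, \Theta_{h}. \]
We must show that $G_{m}$ equals
\[ \tilde{G}_{m} := C_{h} \sum_{\{S,S'\}} \frac{(|S|-1)! \, (|S'|-1)!}{m!} \,\, b_{S}^{2h}, \]
where the sum is over the unordered splittings of $\{0, \ldots, m\}$ into two non-empty sets. For $m=1$ this follows from the dilaton equation, with
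\[ C_{h} = \frac{2h}{2^{h} \, h!} \int_{\Mb_{h,2}} \lambda_{h} \lambda_{h-1} (\psi_{1} + \psi_{2})^{h}. \]
Each monomial in this integral is positive, by Faber's intersection number formula (cf. \cite{F}, \cite{LkX}) and the string equation.

Now let $m \geq 2$. Apply Lemma~\ref{lem:basic} with weights $a_{0}, \ldots, a_{m+1}$ and $a_{x}=a_{y}=0$, and integrate against $\lambda_{h} \lambda_{h-1} \psi_{x} \psi_{y}^{m}$. Only two kinds of divisors contribute. Either $x$ is on a rational tail with two other markings, or $y$ is on a rational tail with $m+1$ other markings. We obtain
\begin{equation} \label{eqn:rec}
 \sum_{i<j} (a_{i}+a_{j}) \, G_{m}(a_{i}+a_{j}, \ldots) = - C_{h} \sum_{j} a_{j}^{2h+1},
\end{equation}
where the dots stand for the remaining weights.

The polynomial $\tilde{G}_{m}$ also satisfies \eqref{eqn:rec}. Indeed, fix a splitting $\{S,S'\}$ of $\{0, \ldots, m+1\}$. If $|S| \geq 2$, the pairs $i<j$ in $S$ contribute
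\[ C_{h} \, \frac{(|S|-1)! \, (|S'|-1)!}{m!} \,\, a_{S}^{2h+1} \]
to the left hand side. Since $a_{S'}=-a_{S}$, the contributions of $S$ and $S'$ cancel unless one of them is a single index $j$. In that case their sum is $-C_{h} a_{j}^{2h+1}$.

Eliminate $b_{0}$ and let $\phi(b_{1}, \ldots, b_{m}) = G_{m} - \tilde{G}_{m}$. Setting one weight equal to zero turns $G_{m}$ into $G_{m-1}$ by the string equation, and it turns $\tilde{G}_{m}$ into $\tilde{G}_{m-1}$. By induction, the symmetric polynomial $\phi$ is divisible by $b_{1} \cdots b_{m}$.

Suppose that $\phi \neq 0$. Choose a monomial $b^{\nu}$ of $\phi$ with the largest possible number $r$ of exponents equal to $1$. Eliminate $a_{0}$ from the homogeneous equation for $\phi$ given by \eqref{eqn:rec}, and consider the coefficient of $a_{1}^{\nu_{1}} \cdots a_{m}^{\nu_{m}} a_{m+1}$. A pair $(0,j)$ does not contribute, because its term is independent of $a_{j}$. A pair in which both exponents exceed $1$ does not contribute either, because it would come from a monomial of $\phi$ with $r+1$ exponents equal to $1$. Each of the remaining pairs contributes a positive multiple of the coefficient of $b^{\nu}$. This contradiction shows that $\phi=0$.
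$\Box$

On the side of smaller genus we will meet the polynomial
\[ Q_{h,k}(T) := \pi_{*} \Big( \big( (k+1) \psi_{x} - \psi_{\star} \big) \, \psi_{x}^{k} \, \Theta_{h} \Big). \]
The markings $T \cup \{x, \star\}$ and their weights are as in the definition of $P_{h,m}(T)$.

\begin{lem} \label{lem:star}
After restriction to $\M_{h,1}$, and modulo $k$-degenerate polynomials,
\[ (k+1) \, a_{T} \, P_{h,k+1}(T) - \sum_{j \in T} a_{T \setminus j} \, P_{h,k}(T \setminus j)
   \equiv a_{T} \, Q_{h,k}(T). \]
\end{lem}
{\bf Proof}:
Take $y = \star$ in Lemma~\ref{lem:basic}, multiply by $\psi_{x}^{k}$ and push forward. Over $\M_{h,1}$ only divisors with a rational side occur. If the rational side contains $x$, the contribution is $k$-degenerate as before. If it contains $\star$, the push-forward vanishes unless it contains exactly one other marking $j$. Since $a_{\star}=-a_{T}$, we get
\[ a_{T} \, \pi_{*} ( \psi_{\star} \psi_{x}^{k} \Theta_{h} )
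   \equiv \sum_{j \in T} a_{T \setminus j} \, P_{h,k}(T \setminus j). \]
This is the assertion.
$\Box$

For the rest of this section let $T = \{1, \ldots, 2k\}$. For a sequence $\bn = (n_{1}, \ldots, n_{k})$ of positive integers with sum $h$, define
\[ \nabla_{\bn} := \prod_{\alpha=1}^{k} (\partial_{2\alpha-1} - \partial_{2\alpha})^{2n_{\alpha}},
   \qquad Z_{\bn} := \nabla_{\bn} \, Q_{h,k}(T) \in H^{2(h-k)}(\M_{h,1}). \]
Up to the factor $\prod (2n_{\alpha})!$, the class $Z_{\bn}$ is the coefficient of $\prod t_{\alpha}^{2n_{\alpha}}$ in the value of $Q_{h,k}$ at $(t_{1}, -t_{1}, \ldots, t_{k}, -t_{k})$. So we may assume $a_{T}=0$ when we compute it.

Let $\M_{h}^{1} \rightarrow \M_{h,1}$ be the bundle of non-zero tangent vectors at $\star$. Let $\cC \rightarrow \M_{h}^{1}$ be the universal curve, $K$ its relative canonical class, and $p$ the class of the section $\star$. Then $Kp = p^{2} = 0$. We write $\kappa_{j}$ for the push-forward of $K^{j+1}$, so that $\kappa_{0}=2h-2$. For a Laurent series $f = \sum f_{j} z^{j}$ we put
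\[ \{ f \} := \sum_{j \geq 1} f_{j} \, \kappa_{j-1}. \]
Let $\E_{z}$ denote the formal expectation over a centered Gaussian variable $w$ of variance $z$. Introduce variables $u_{0}, u_{1}, \ldots$, set
\[ q := 1 + u_{2}, \qquad v := u_{0} + \tfrac{1}{2} u_{1}^{2}, \]
and define
\[ \Psi(z) = \sum_{j \geq 0} \Psi_{j} z^{j}
   := q^{-1/2} \,\, \E_{z/q} \exp \Big( - \frac{1}{z} \sum_{j \geq 3} u_{j} \frac{w^{j}}{j!} \Big). \]
Thus $\Psi_{0} = q^{-1/2}$, and for $j \geq 1$
\begin{equation} \label{eqn:Psi}
 \frac{\Psi_{j}}{\Psi_{0}} = - \frac{u_{2j+2}}{2^{j+1} (j+1)! \, q^{j+1}}
     + \left( \mbox{terms of order at least two in } u_{3}, u_{4}, \ldots \right).
\end{equation}
Finally, put
\[ \Omega := \exp \{ -z \log \Psi \}, \qquad
   \Gamma_{m} := \left\{ \frac{z^{m} e^{v/z}}{\Psi} \right\}, \qquad
   L_{n} := \frac{1}{2} \sum_{i+j=2n} (-1)^{j} \frac{\partial^{2}}{\partial u_{i} \, \partial u_{j}}. \]

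\begin{lem} \label{lem:wick}
The pull-back of $Z_{\bn}$ to $\M_{h}^{1}$ is $\prod_{\alpha} 2 \, (2n_{\alpha})!$ times
\begin{equation} \label{eqn:wick}
 \left. L_{n_{1}} \cdots L_{n_{k}} \left[ \, q \, \Omega \left( (k+1) \Gamma_{k+1} - u_{0} \Gamma_{k}
      + \frac{u_{0}^{k-1} u_{1}^{2}}{(k-1)! \, q} \right) \right] \right|_{u=0}.
\end{equation}
\end{lem}
{\bf Proof}:
We first contract the rational tails. Let $\rho$ be the resulting map to the fibre power $\cC^{T \cup \{x\}}$, and let $\Delta_{ij}$ be the diagonals. The class $\theta$ is the pull-back of
\[ \vartheta = \frac{1}{2} \sum_{i} a_{i}^{2} K_{i} - \sum_{i<j} a_{i} a_{j} \Delta_{ij}. \]
The restriction of $\vartheta$ to a diagonal has the same form, with the weights added. Moreover
\begin{equation} \label{eqn:contract}
 \rho_{*} ( \psi_{x}^{m} \psi_{\star}^{l} ) = \sum_{B,B'} \,\,
    \prod_{i \in B} \Delta_{xi} \, \prod_{i \in B'} p_{i} \cdot (K_{x}+p_{x})^{m-|B|} \, p_{x}^{\, l-|B'|},
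\end{equation}
where $B, B' \subset T$ are disjoint, $|B| \leq m$ and $|B'| \leq l$. With no markings in $T$, this says $\psi_{x}=K+p$ and $\psi_{\star}=p$. The general case follows by adding one marking at a time and using the comparison formula for $\psi$ classes.

Next we integrate $e^{\vartheta}$ over the fibres, by an expansion in connected graphs of the kind used in \cite{I2}. Since $\Delta_{ij}^{2} = -K \Delta_{ij}$, we have
\[ e^{-a_{i} a_{j} \Delta_{ij}} = 1 - \Delta_{ij} \, \frac{e^{a_{i} a_{j} K} - 1}{K}. \]
Hence $e^{\vartheta}$ is a sum over set partitions, in which a block $B$ contributes its small diagonal times $c_{B}(K)$, where
\[ c_{B}(z) = (-z)^{1-|B|} \prod_{i \in B} e^{a_{i}^{2} z/2}
     \sum_{G} \, \prod_{ij \in G} \left( e^{a_{i} a_{j} z} - 1 \right) \]
and $G$ runs over the connected graphs on $B$. Take commuting variables $\epsilon_{i}$ with $\epsilon_{i}^{2}=0$. Write $\epsilon_{B} = \prod_{i \in B} \epsilon_{i}$ and $u(w) = \sum_{i \in T} \epsilon_{i} e^{a_{i} w}$. Since $\E_{z} e^{aw} = e^{a^{2} z/2}$, the exponential formula gives
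\[ W(z) := \sum_{B \neq \emptyset} \epsilon_{B} \, c_{B}(z) = -z \log \E_{z} \, e^{-u(w)/z}. \]

The blocks which contain no distinguished point can be integrated out, and together they give $\exp \{W\}$. A distinguished point at which $b$ markings have been merged varies $u$ in the direction $u^{b}/b!$. So a block containing one distinguished point gives a first variation
\[ W'[\phi] = \frac{\E_{z} ( \phi \, e^{-u/z} )}{\E_{z} \, e^{-u/z}}, \]
and a block containing two gives a second variation $W''[\phi, \chi]$.

Let $w_{0}$ be the nilpotent solution of $w_{0} + u'(w_{0}) = 0$, and substitute $u_{j} = u^{(j)}(w_{0})$. Shifting $w$ by $w_{0}$ gives $\E_{z} e^{-u/z} = e^{-v/z} \Psi(z)$. Therefore $W = v - z \log \Psi$ and $\exp\{W\} = \Omega$. Since $W(0)=v$ is the critical value of $w^{2}/2 + u(w)$, we also have
\[ W'[\phi](0) = \phi(w_{0}), \qquad W''[\phi,\chi](0) = - \frac{\phi'(w_{0}) \, \chi'(w_{0})}{q}. \]
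Put $\tilde{\Gamma}_{m} = \{ \sum_{b \leq m} z^{m-b} \, W'[u^{b}/b!] \}$, and recall that $Kp=p^{2}=0$. By \eqref{eqn:contract}, the push-forwards of $\psi_{x}^{m} e^{\theta}$ and $\psi_{x}^{k} \psi_{\star} e^{\theta}$ are the coefficients of $\epsilon_{T}$ in
\[ \Omega \left( \tilde{\Gamma}_{m} + \frac{u_{0}^{m-1}}{(m-1)!} \right) \]
and in
\[ \Omega \left( u_{0} \Big( \tilde{\Gamma}_{k} + \frac{u_{0}^{k-1}}{(k-1)!} \Big)
      - \frac{u_{0}^{k-1} u_{1}^{2}}{(k-1)! \, q} + \frac{u_{0}^{k}}{k!} \right) \]
respectively. In the second expression, the first two terms come from $B'=\{i\}$, with $i$ and $x$ in different blocks or in the same block. The last term comes from $B' = \emptyset$. It follows that $Q_{h,k}(T)$ is the part of degree $2h$ in the coefficient of $\epsilon_{T}$ in
\[ \Omega \left( (k+1) \tilde{\Gamma}_{k+1} - u_{0} \tilde{\Gamma}_{k}
      + \frac{u_{0}^{k-1} u_{1}^{2}}{(k-1)! \, q} \right). \]
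Extending the sum in $\tilde{\Gamma}_{m}$ to all $b$ turns it into $\Gamma_{m}$. For $m \geq k$ the added terms are $k$-degenerate, so they are killed by $\nabla_{\bn}$. We may thus drop the tildes.

It remains to apply $\nabla_{\bn}$ at $a=0$. Let $H(w)$ be a power series in $u(w)$ and its derivatives. Lagrange's formula says that
\[ \frac{H(w_{0})}{1+u''(w_{0})} = \sum_{j \geq 0} \frac{(-1)^{j}}{j!}
      \left. \frac{d^{j}}{dw^{j}} \left( u'(w)^{j} H(w) \right) \right|_{w=0}. \]
The derivative $d/dw$ multiplies the coefficient of $\epsilon_{T}$ by $a_{T}=0$, so only $j=0$ contributes. At the cost of one factor $q$, we can therefore substitute $u_{j} = u^{(j)}(0) = \sum_{i} \epsilon_{i} a_{i}^{j}$. Finally,
\[ (\partial_{1} - \partial_{2})^{2n} \, a_{1}^{i} a_{2}^{j} = (-1)^{j} (2n)! \qquad \mbox{for } i+j=2n. \]
Hence the pair with index $\alpha$ contributes the operator $2 \, (2n_{\alpha})! \, L_{n_{\alpha}}$.
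$\Box$

For a partition $\nu = (\nu_{1}, \ldots, \nu_{r})$ with $r \leq k$, let $\bn(\nu)$ be the sequence $(\nu_{1}+1, \ldots, \nu_{r}+1, 1, \ldots, 1)$ of length $k$.

\begin{pro} \label{pro:Z}
(a) For $k=1$, we have $Z_{(h)} \neq 0$ for all $h \geq 1$.

(b) For $k=2$, we have $Z_{(2,1)} \neq 0$.

(c) For $k \geq 3$ and $0 \leq e \leq k/2$, the classes $Z_{\bn(\nu)}$ with $\nu \in \cP(e)$ are linearly independent in $H^{2e}(\M_{k+e,1})$.
\end{pro}
{\bf Proof}:
(a) Take the weights $(t,-t)$ and forget $\star$ by the string and dilaton equations. This gives
\[ \varepsilon(Q_{h,1}) = \big( 2 - (2h+1) \big) \, C_{h} \, t^{2h} \neq 0. \]

(b) Here $h=3$, and $Z_{(2,1)}$ is a divisor class. We compute its degree on a fibre $C$ of $\M_{3,1} \rightarrow \M_{3}$. By the string and dilaton equations, forgetting $\star$ replaces $3\psi_{x}^{3} - \psi_{\star} \psi_{x}^{2}$ by $-6 \psi_{x}^{2}$. As in \eqref{eqn:contract}, the push-forward of $\psi_{x}^{2}$ to $C^{5}$ is
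\[ \sum_{i<j} \Delta_{xi} \Delta_{xj} + \sum_{i} K_{x} \Delta_{xi}. \]
Each term leaves three points free to move. If their weights are $b_{1}, b_{2}, b_{3}$, then the integral of $\Theta_{3}$ is the degree $6 \, b_{1}^{2} b_{2}^{2} b_{3}^{2}$ of the Abel-Jacobi map from $C^{3}$ to the Jacobian. Since $K$ has degree $4$, the integral of $\psi_{x}^{2} \Theta_{3}$ is
\[ 6 \sum_{i<j} (a_{i}+a_{j})^{2} a_{i}^{2} a_{j}^{2} + 24 \sum_{i<j<l} a_{i}^{2} a_{j}^{2} a_{l}^{2}. \]
At $(t_{1},-t_{1},t_{2},-t_{2})$ this equals $72 \, t_{1}^{2} t_{2}^{2} (t_{1}^{2} + t_{2}^{2})$. The coefficient of $t_{1}^{4} t_{2}^{2}$ is non-zero.

(c) Let $h=k+e$, so that $3e \leq h$. The $\kappa$ classes are algebraically independent in stable cohomology (\cite{Mi}, \cite{Mo}). Stable cohomology injects into $H^{*}(\M_{h}^{1})$ in degrees at most $2h/3$ (\cite{Bo}, \cite{RW}). So the $\kappa$ monomials of degree $e$ are linearly independent on $\M_{h}^{1}$, and we may regard \eqref{eqn:wick} as a formal polynomial in $\kappa_{1}, \kappa_{2}, \ldots$.

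We have $\Omega = \Psi_{0}^{2-2h} \exp ( \sum_{j \geq 1} s_{j} \kappa_{j} )$, where $\sum s_{j} z^{j} = - \log (\Psi / \Psi_{0})$. For the moment treat the $\Psi_{j}$ as indeterminates. The $s_{j}$ and the $\Psi_{j}/\Psi_{0}$ generate the same graded polynomial ring. So for each $\mu \in \cP(e)$ with $m$ parts there is a linear functional $\varphi_{\mu}$ on $\kappa$ polynomials, zero outside degree $e$, such that
\[ \varphi_{\mu}(\Omega) = \Psi_{0}^{2-2h-m} \, \Psi_{\mu_{1}} \cdots \Psi_{\mu_{m}}. \]
Let $\nu \in \cP(e)$ have $r \leq m$ parts. We claim that $\varphi_{\mu}(Z_{\bn(\nu)}) \neq 0$ if and only if $\nu = \mu$. This proves (c), since the matrix of these numbers is then triangular when the partitions are ordered by their number of parts.

Give $u_{0}$ level $2$, give $u_{1}$ level $1$, and give the other $u_{j}$ level $0$. The operator $L_{1}$ lowers the level by exactly $2$. For $n \geq 2$, the operator $L_{n}$ lowers it by at most $2$, and only its term $\partial_{u_{0}} \partial_{u_{2n}}$ lowers it by $2$. Thus only terms of level between $2(k-r)$ and $2k$ contribute to \eqref{eqn:wick}.

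We have $\partial \Omega / \partial \Psi_{i} = - \Omega \, \{ z^{i+1}/\Psi \}$. Up to terms of level greater than $2k$, it follows that
\[ \Omega \, \big( (k+1) \Gamma_{k+1} - u_{0} \Gamma_{k} \big)
   = - \sum_{i=0}^{k} \left( (k+1) \frac{v^{k-i}}{(k-i)!} - u_{0} \frac{v^{k-1-i}}{(k-1-i)!} \right)
     \frac{\partial \Omega}{\partial \Psi_{i}}, \]
where $1/(-1)!=0$. The $i$-th term has level $2(k-i)$. For $i \geq 1$ it is killed by $\varphi_{\mu}$ unless $i$ is a part of $\mu$. In that case $i>m \geq r$ by the definition of $\cP(e)$, and the level is too low. So after applying $\varphi_{\mu}$, we may replace the square bracket in \eqref{eqn:wick} by
\[ q^{h} \prod_{j=1}^{m} \frac{\Psi_{\mu_{j}}}{\Psi_{0}} \cdot
   \left[ (2h-2+m) \, q^{1/2} \left( (k+1) \frac{v^{k}}{k!} - \frac{u_{0} v^{k-1}}{(k-1)!} \right)
      + \frac{u_{0}^{k-1} u_{1}^{2}}{(k-1)! \, q} \right]. \]
This has level exactly $2k$, so each $L_{\nu_{\alpha}+1}$ acts through its term $\partial_{u_{0}} \partial_{u_{2\nu_{\alpha}+2}}$. By \eqref{eqn:Psi}, the result is zero unless $r=m$ and $\nu=\mu$.

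Suppose that $\nu=\mu$, and put $s=k-r \geq 1$. Since $h-e-r=s$, the result is a non-zero multiple of the value at $u=0$ of
\begin{equation} \label{eqn:diag}
 \frac{L_{1}^{s}}{s!} \left[ (2h-2+r) \, q^{s+1/2} \left( (s+1) \frac{v^{s}}{s!} - \frac{u_{0} v^{s-1}}{(s-1)!} \right)
      + q^{s-1} \frac{u_{0}^{s-1} u_{1}^{2}}{(s-1)!} \right].
\end{equation}
Here $L_{1} = \partial_{u_{0}} \partial_{u_{2}} - \frac{1}{2} \partial_{u_{1}}^{2}$. For any power series $\phi$ we have
\[ \left. e^{L_{1}} \big( e^{t v} \phi(u_{2}) \big) \right|_{u=0} = (1+t)^{-1/2} \phi(t), \]
and an extra factor $u_{0}$ replaces $\phi$ by $\phi'$. Hence $L_{1}^{s}/s!$, evaluated at $u=0$, sends
\[ q^{s+1/2} \frac{v^{s}}{s!} \mapsto 1, \qquad
   q^{s+1/2} \frac{u_{0} v^{s-1}}{(s-1)!} \mapsto s + \frac{1}{2}, \qquad
   q^{s-1} \frac{u_{0}^{s-1} u_{1}^{2}}{(s-1)!} \mapsto -1. \]
So the value of \eqref{eqn:diag} is $h-2+r/2$. This is positive because $h \geq 3$.
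$\Box$

\section{Proof of the main theorem}
\label{sec:proof}

We choose the operator in Theorem~\ref{thm:rel} so that the class $Z_{\bn}$ appears as a leading residue. Let $\bn = (n_{1}, \ldots, n_{k})$ be a sequence of positive integers with sum $|\bn|$, and assume that $g \geq 3|\bn|+1$. Let $\bar{\partial}$ be the average of the three operators $\partial_{i}$ with $i \in N_{1}$. Put
\[ \sigma_{j} := \sum_{i \in N_{1}} (\partial_{i} - \bar{\partial})^{j}, \qquad
   {\sf F}_{\bn} := \sigma_{3} \, \sigma_{2}^{\, g-1-3|\bn|} \, \prod_{\alpha=1}^{k} {\sf D}_{\alpha}^{n_{\alpha}}. \]
This operator has degree $2g+1$ and is symmetric in each triple. Since $a_{J}=-a_{I}$, the residues of the corresponding identity \eqref{eqn:main} are
\[ r_{h}(\bn) = {\sf F}_{\bn} \sum_{I \sqcup J = N} a_{I}
   \Big( P_{h,k}(I) \times P_{g-h,k+1}(J) - P_{h,k+1}(I) \times P_{g-h,k}(J) \Big). \]
We apply $\varepsilon$ to the factor of genus $g-h$.

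\begin{pro} \label{pro:lead}
If $h<|\bn|$, then $(1 \otimes \varepsilon) \, r_{h}(\bn) = 0$. If $h=|\bn|$, then $(1 \otimes \varepsilon) \, r_{h}(\bn)$ is a non-zero multiple of $Z_{\bn}$.
\end{pro}
{\bf Proof}:
By Lemma~\ref{lem:socle},
\[ (1 \otimes \varepsilon) \, r_{h}(\bn)
   = C_{g-h} \sum_{S \subset N} {\sf F}_{\bn} \left( a_{S}^{2g-2h} \, R_{S} \right), \]
where $R_{S}$ is a homogeneous polynomial of degree $2h+1$ in the variables $a_{i}$ with $i \notin S$. If $S$ contains two elements of one triple, then its term is killed by ${\sf F}_{\bn}$. So assume that $S$ meets each triple at most once.

For $i,j \notin S$, the operator $\partial_{i} - \partial_{j}$ acts only on $R_{S}$. The operator ${\sf D}_{\alpha}^{n_{\alpha}}$ contains $2n_{\alpha}$ such factors if $S$ meets $N_{\alpha}$, and $6n_{\alpha}$ such factors if it does not. If $h<|\bn|$, their total number exceeds the degree of $R_{S}$, and every term vanishes. If $h=|\bn|$, the only remaining sets $S$ are those which meet each triple exactly once. There are $3^{k}$ of them, and by symmetry their contributions are equal.

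Fix such a set $S$. Its complement $T$ is a union of $k$ pairs, which we label as in Section~\ref{sec:one}. The sets $J$ which contribute are $S \cup \{j\}$ with $j \in T$, and $S$ itself. Their coefficients in Lemma~\ref{lem:socle} are $1/(k(k+1))$ and $1/k$. Hence
\[ R_{S} = \frac{1}{k(k+1)} \sum_{j \in T} a_{T \setminus j} \, P_{h,k}(T \setminus j)
           - \frac{1}{k} \, a_{T} \, P_{h,k+1}(T). \]
We have $a_{T}=-a_{S}$. So Lemmas \ref{lem:star} and \ref{lem:pigeon} give
\[ {\sf F}_{\bn} \left( a_{S}^{2g-2h} R_{S} \right)
   = \frac{1}{k(k+1)} \, {\sf F}_{\bn} \left( a_{S}^{2g-2h+1} \, Q_{h,k}(T) \right). \]

Write ${\sf F}_{\bn} = {\sf F}' \, \nabla_{\bn}$. The factor $\nabla_{\bn}$ acts only on $Q_{h,k}(T)$ and turns it into the constant $Z_{\bn}$. The number ${\sf F}' a_{S}^{2g-2h+1}$ is $(2g-2h+1)!$ times the value of ${\sf F}'$ at $\partial_{i}=1$ for $i \in S$ and $\partial_{i}=0$ for $i \in T$. At this point $\sigma_{2}=2/3$ and $\sigma_{3}=2/9$, and the remaining factors equal $1$. We conclude that
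\[ (1 \otimes \varepsilon) \, r_{h}(\bn) = \frac{3^{k} \, (2g-2h+1)! \, C_{g-h}}{k(k+1)}
      \cdot \frac{2}{9} \left( \frac{2}{3} \right)^{g-1-3h} Z_{\bn}. \]
$\Box$

\vspace{10pt}
\noindent
{\bf Proof of Theorem \ref{thm:odd}}:

Fix $k$ and a set of sequences $\bn$ of length $k$ with $3|\bn|+1 \leq g$. Suppose that for each $h$, the classes $Z_{\bn}$ with $|\bn|=h$ in this set are linearly independent. Then the residue vectors of the operators ${\sf F}_{\bn}$ are linearly independent. Indeed, given a linear relation among them, let $h$ be the smallest value of $|\bn|$ which occurs. Then $h<g/2$. By Proposition~\ref{pro:lead}, applying $1 \otimes \varepsilon$ to the $h$-th residue gives a non-trivial relation among the $Z_{\bn}$ with $|\bn|=h$, a contradiction. By Lemma~\ref{lem:gysin} with $d=g-k$, the number of sequences in the set is therefore a lower bound for
\[ \dim {\rm gr}^{W}_{2g-2k} \, H^{2g-2k-1}(\M_{g}). \]

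For part (c), take $k=1$ and the sequences $(h)$ with $1 \leq h \leq (g-1)/3$, and use Proposition~\ref{pro:Z}(a).

For part (b), take the sequences $\bn(\nu)$ with $\nu \in \cP(e)$ and $0 \leq e \leq E$. They satisfy $|\bn(\nu)| = k+e \leq (g-1)/3$, and Proposition~\ref{pro:Z}(c) applies.

For part (a), write $i=2g-2k-1$. The assumption on $i$ means that $1 \leq k \leq (g-1)/3$. The cases $k=1$ and $k \geq 3$ are contained in parts (c) and (b). For $k=2$, take the sequence $(2,1)$, which is allowed because $g \geq 10$, and use Proposition~\ref{pro:Z}(b).
$\Box$

\vspace{10pt}
We close with the smallest example, $g=4$ and $k=1$. Here ${\sf F} = \sigma_{3} {\sf D}_{1}$, and Faber's formula gives $C_{1} = 1/12$, $C_{2} = 1/720$ and $C_{3} = 1/30240$. Write $A_{j} = a_{1}^{j} + a_{2}^{j} + a_{3}^{j}$. By Lemma~\ref{lem:socle}, the values of $\varepsilon \otimes \varepsilon$ on the terms of \eqref{eqn:main} of types $(1,3)$ and $(2,2)$ are
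\[ \frac{C_{1} C_{3}}{2} \, {\sf F} (A_{3} A_{6} + A_{2} A_{7}) = - \frac{1}{108},
   \qquad \frac{C_{2}^{2}}{2} \, {\sf F} (A_{4} A_{5}) = \frac{1}{108}. \]
Their sum is zero, as it must be, since it is the integral of \eqref{eqn:main} against $\lambda_{4} \lambda_{2}$. The class with these residues spans the group $H^{5}(\M_{4})$, which by \cite{T} is one-dimensional and has weight $6$.

\end{document}
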